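\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Rational homotopy type of diagonal arrangements in closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented smooth manifold of dimension at least four with $b_1(M)=0$, and let $A$ be a Poincar\'e duality model of $M$. For every arrangement $\A$ of diagonals in $M^n$, we show that an explicit finite-dimensional algebra $E(A,\A)$ is a rational model of the complement. Hence the rational cohomology ring and the rational homotopy type of the complement depend only on $\A$ and on the rational homotopy type of $M$. No algebraic structure on $M$ and no condition on the intersection lattice are needed. All arrangements are treated at once, by showing that the monoidal presheaf of forms supported near the diagonals is equivalent to a presheaf of ideals in $A^{\otimes n}$. As an application, we prove that the algebra of B\"okstedt and Minuz is a rational model of the chromatic configuration space $F(M,G)$ for every graph $G$.
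\end{abstract}

\maketitle

\section{Introduction}

The theorem of Orlik and Solomon \cite{OS} describes the cohomology ring of a complex hyperplane complement in terms of its intersection lattice. For arrangements in a smooth projective variety, weights in cohomology provide finite models. This was done by Kriz \cite{Kriz} and Totaro \cite{Totaro} for configuration spaces, by Dupont \cite{Dupont} for hypersurfaces, and by Zakharov \cite{Zakharov} for subvarieties of any codimension.

\vskip .2cm

Much less is known for smooth manifolds. Chen, L\"u and Wu \cite{CLW} showed that, when the intersection poset is locally geometric, the cohomology ring of the complement is computed by an Orlik--Solomon algebra with coefficients in a monoidal presheaf of cochains. Their main example is the chromatic configuration space of a simple graph $G$ with vertex set $V$,
$$F(M,G)=\{x\in M^V\mid x_v\neq x_w \text{ for every edge } vw \text{ of } G\}.$$
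The presheaf is infinite-dimensional and depends on the actual open sets of $M^V$. They reduce it to finite data when $M$ is projective, and, with $\mathbb{Z}_2$ coefficients, when the diagonal class vanishes.

\vskip .2cm

In this paper we determine this presheaf in characteristic zero, with all its products. Throughout, \emph{$M$ is a closed connected oriented smooth manifold of dimension $m\geq 4$ with $H^1(M;\Q)=0$}. By \cite{LS1}, its rational homotopy type has a model $A$ which is a finite-dimensional commutative differential graded algebra (cdga) satisfying Poincar\'e duality.

A partition $\pi$ of a finite set $V$ determines the diagonal $M_\pi\subset M^V$, on which $x_v=x_w$ whenever $v\sim_\pi w$. A \emph{diagonal arrangement} is any set $\A$ of non-discrete partitions of $V$, and its complement is
$$F(M,\A)=M^V-\bigcup_{\pi\in\A}M_\pi .$$
Examples are the configuration spaces of graphs and hypergraphs, and the spaces of tuples in which no $k$ points coincide. On the algebraic side, put
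$$J_\pi=\{x\in A^{\otimes V}\mid (a_v-a_w)x=0\text{ for all }a\in A\text{ and }v\sim_\pi w\},$$
where $a_v$ denotes $a$ placed in the factor $v$. Adjoin to $A^{\otimes V}$ exterior generators $e_\pi$, $\pi\in\A$, of degree $-1$ with $de_\pi=1$, and consider the sub-cdga
$$E(A,\A)=\bigoplus_{S\subset\A}J_{\vee S}\cdot e_S .$$
Here $\vee S$ is the join of the partitions in $S$, and $e_S$ is the product of the corresponding generators. Our main result is the following.

\begin{thm}\label{main}
For every Poincar\'e duality model $A$ of $M$ and every diagonal arrangement $\A$, the cdga $E(A,\A)$ is a rational model of $F(M,\A)$. In particular, as algebras,
$$H^*(F(M,\A);\Q)\cong H^*(E(A,\A)).$$
The model is equivariant for the group of permutations of $V$ preserving $\A$.
\end{thm}

\begin{cor}\label{invariance}
The rational homotopy types of $F(M,\A)$ and of its quotients by groups of permutations depend only on the combinatorial data and on the rational homotopy type of $M$.
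\end{cor}

Theorem \ref{main} comes from a statement in which no arrangement appears. In Section \ref{forms} we define a strictly commutative version $\pi\mapsto\C_\pi$ of the presheaf of \cite{CLW}, made of forms supported near $M_\pi$.

\begin{thm}\label{presheaf}
The monoidal presheaves $\pi\mapsto\C_\pi$ and $\pi\mapsto J_\pi\otimes\R$ on the partition lattice of $V$ are connected by a zigzag of multiplicative quasi-isomorphisms, equivariant for all permutations of $V$.
\end{thm}

The proof has three parts.
\begin{itemize}
\item[(A)] We construct an algebra $K$ of graphs with short and long edges. Connectivity by short edges gives it a family of ideals $K_\pi$, whose cohomology is controlled by explicit homotopies.
\item[(B)] We evaluate these graphs in two ways, by integration over $M$ and by the trace of $A$. Singular edges are never allowed to connect two of the points $x_v$, so the integrals are smooth forms on all of $M^V$, with the required supports.
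\item[(C)] We prove that the two evaluations are homotopic on graphs without external vertices. This is where the hypotheses $m\geq4$ and $H^1(M;\Q)=0$ are used in earnest.
\end{itemize}

For chromatic configuration spaces the model can be made smaller. Let $R(A,G)$ be the graded commutative $A^{\otimes V}$-algebra with a generator $g_{vw}$ of degree $m-1$ for each oriented edge $vw$ of $G$, subject to
\begin{gather}
g_{wv}=(-1)^mg_{vw},\qquad g_{vw}^2=0,\qquad (a_v-a_w)g_{vw}=0,\label{rel1}\\
\sum_{j=1}^k(-1)^{(m-1)j}g_{v_1v_2}\cdots\widehat{g_{v_jv_{j+1}}}\cdots g_{v_kv_1}=0\label{rel2}
\end{gather}
for all $a\in A$ and all cycles $(v_1,\dots,v_k)$ of $G$. Its differential sends $g_{vw}$ to the diagonal class $\Delta_{vw}$ of $A$. This is the algebra introduced by B\"okstedt and Minuz \cite{BM}.

\begin{thm}\label{chromatic}
For every simple graph $G$, the cdga $R(A,G)$ is a rational model of $F(M,G)$.
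\end{thm}

\begin{cor}\label{formal}
If $M$ is formal, then as algebras
$$H^*(F(M,G);\Q)\cong H^*(R(H^*(M;\Q),G)).$$
\end{cor}

\noindent\textbf{Comparison with known results.}
\begin{itemize}
\item For projective $M$, Corollary \ref{formal} is proved in \cite{CLW}, and the corresponding models are due to Zakharov \cite{Zakharov}; see also Cirici and Horel \cite{CH}. These proofs use weights, which a smooth manifold does not have. The shape of $E(A,\A)$ is that of Zakharov's model, and goes back to the relative atomic complex of Yuzvinsky \cite{Yuz2}.
\item For complete graphs, Theorem \ref{chromatic} is the conjecture of Lambrechts and Stanley \cite{LS2}. For simply connected $M$, Idrissi \cite{Idrissi} proved it over $\R$, and Campos and Willwacher \cite{CW} proved real homotopy invariance independently. Willwacher \cite{Will} obtained rational models for parallelized manifolds. From \cite{Idrissi,CW} we take the use of decorated graphs, the comparison of two partition functions, and the degree count in part (C). Their integrals are in general singular along all the diagonals, so they do not define forms on $F(M,\A)$. The algebra $K$ and its ideals are what is new in our proof.
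\item Additive information was already available. Baranovsky and Sazdanovi\'c \cite{BS} studied the homology of $F(M,G)$, and Petersen \cite{Petersen} expressed the compactly supported cohomology of $F(M,\A)$ through the cochains of $M$. By duality this gives the groups $H^*(F(M,\A))$, but not their products.
\item Idrissi \cite{Idrissi2} recently proved integral homotopy invariance of $F(M,G)$ when $M$ is $c$-connected, $c\geq2$, and $G$ is chordal with clique number at most $c$. Chordality provides fibrations that are absent for other graphs. Corollary \ref{invariance} is only rational, but it places no restriction on the arrangement.
\item The splitting of a propagator into a short and a long part is borrowed from renormalization theory \cite{Costello}. Operations supported near diagonals were studied by Johnson-Freyd \cite{JF}. The treatment of boundary faces and of bivalent vertices is due to Kontsevich \cite{Kon}, and the descent from $\R$ to $\Q$ follows Sullivan \cite{Sullivan}.
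\end{itemize}

Section \ref{prelim} fixes the algebraic framework, and Section \ref{forms} defines the presheaf of forms. Parts (A) and (B) are carried out in Section \ref{graphs}. Section \ref{comparison} contains part (C) and the proofs of Theorems \ref{main} and \ref{presheaf}. Section \ref{application} treats chromatic configuration spaces. Two algebraic lemmas are proved in the appendix.

\section{Preliminaries}\label{prelim}

All cdgas are $\mathbb{Z}$-graded, and all signs follow the Koszul rule.

\subsection{Monoidal presheaves of ideals}
Let $\Pi_V$ be the lattice of partitions of $V$, where $\sigma\geq\pi$ means that $\sigma$ is coarser than $\pi$. The discrete partition is $\mathbf{0}$. We identify a partition with its set of blocks, and write $r(\pi)=|V|-|\pi|$.

\begin{defn}
A \emph{$\Pi_V$-algebra} is a cdga $P$ with differential ideals $P_\pi$, $\pi\in\Pi_V$, such that
$$P_{\mathbf 0}=P,\qquad P_\sigma\subset P_\pi\ \text{ for }\sigma\geq\pi,\qquad P_\pi P_\sigma\subset P_{\pi\vee\sigma}.$$
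A \emph{weak equivalence} is a map of cdgas which restricts to a quasi-isomorphism $P_\pi\to P'_\pi$ for every $\pi$.
\end{defn}

This is a special kind of monoidal presheaf in the sense of \cite{CLW}. For a diagonal arrangement $\A$, we form the cdga
$$E(P,\A)=\bigoplus_{S\subset\A}P_{\vee S}\cdot e_S\ \subset\ P\otimes\textstyle\bigwedge(e_\pi\mid\pi\in\A),\qquad de_\pi=1.$$
Its filtration by $|S|$ gives a spectral sequence with $E_1=\bigoplus_SH^*(P_{\vee S})e_S$. Hence $E(-,\A)$ takes weak equivalences to quasi-isomorphisms.

\subsection{Poincar\'e duality algebras}
A \emph{Poincar\'e duality cdga} of dimension $m$ is a finite-dimensional connected cdga $A$ with a trace $\int:A^m\to\Q$, such that $\int da=0$ and the pairing $(a,b)\mapsto\int ab$ is perfect. Every nonnegatively graded cdga whose cohomology is a connected Poincar\'e duality algebra with $H^1=0$ is quasi-isomorphic to one of these \cite{LS1}. We fix such a model $A$ of $M$, and scale its trace so that it agrees with $\int_M$ on cohomology.

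Let $\int_u$ be the operator of degree $-m$ that applies the trace to the tensor factor $u$. The \emph{diagonal class} $\Delta\in(A\otimes A)^m$ is characterized by $\int_u\Delta_{uv}a_u=a_v$. It satisfies
\begin{equation}\label{frobenius}
d\Delta=0,\qquad\Delta_{vu}=(-1)^m\Delta_{uv},\qquad\Delta_{uv}a_u=\Delta_{uv}a_v.
\end{equation}
Multiplying its two factors gives the Euler class $\Delta_{uu}$, which is zero if $m$ is odd.

For each $\pi$, choose a spanning tree and a representative in each block. Let $\Delta_\pi$ be the product of the $\Delta_{vw}$ over the edges of these trees. We use the representatives to embed $A^{\otimes\pi}$ in $A^{\otimes V}$. The same conventions will apply to other symbols in place of $\Delta$ and to other algebras in place of $A$.

\begin{lem}\label{J}
The ideals $J_\pi$ make $A^{\otimes V}$ a $\Pi_V$-algebra, and $a\mapsto\Delta_\pi a$ is an isomorphism $A^{\otimes\pi}\to J_\pi$ of degree $m\,r(\pi)$.
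\end{lem}

\begin{proof}
The first assertion is clear. The ideal $J_\pi$ is the orthogonal complement of the kernel of the multiplication $A^{\otimes V}\to A^{\otimes\pi}$, so $\dim J_\pi=\dim A^{\otimes\pi}$. By \eqref{frobenius}, $\Delta_\pi a\in J_\pi$. Integrating out all factors except the representatives recovers $\pm a$.
\end{proof}

The algebra $E(A,\A)$ of the introduction is $E(A^{\otimes V},\A)$ for this structure. It does not depend on the scaling of the trace.

\begin{example}
Let $\A=\{\pi,\sigma\}$ forbid $x_1=x_2=x_3$ and $x_2=x_3=x_4$. The two diagonals are not transverse, and $\Delta_\pi\Delta_\sigma=\pm\Delta_{\pi\vee\sigma}\Delta_{11}$. Thus the Euler class enters the product of $E(A,\A)$, as the excess intersection formula predicts.
\end{example}

\section{A presheaf of forms for diagonal arrangements}\label{forms}

Fix a Riemannian metric on $M$. We need supports that shrink to the diagonals, so we introduce a parameter $\varepsilon$ and take germs at $\varepsilon=0$:
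$$\C=\varinjlim_{\varepsilon_0\to0}\Omega^*(M^V\times(0,\varepsilon_0)),\qquad\Lambda=\varinjlim_{\varepsilon_0\to0}\Omega^*((0,\varepsilon_0)).$$
Then $\C$ is a $\Lambda$-algebra and $H^*(\Lambda)=\R$. For a union of diagonals $Y\subset M^V$ and $c>0$, put
$$U_c(Y)=\{(x,\varepsilon)\mid 0<\varepsilon<1/c,\ \dist(x,Y)>c\varepsilon\}.$$
Let $I_Y\subset\C$ be the ideal of germs that vanish on some $U_c(Y)$, and let $\C_\pi=I_{M_\pi}$.

\begin{lem}\label{supports}
\begin{enumerate}
\item There is a quasi-isomorphism of cdgas $\Omega^*(M^V-Y)\to\C/I_Y$, natural in $Y$.
\item $I_Y+I_{Y'}=I_{Y\cup Y'}$ and $I_Y\cap I_{Y'}=I_{Y\cap Y'}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Cutoff functions show that $\C/I_Y=\varinjlim_c\Omega^*(U_c(Y))$. The projection $U_c(Y)\to M^V-Y$ is a trivial bundle of open intervals.

(2) The first equality follows from a partition of unity. For the second, the triangle inequality gives a constant $c_0$ such that
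$$\dist(x,Y\cap Y')\leq c_0\,(\dist(x,Y)+\dist(x,Y')).\qedhere$$
\end{proof}

It follows that $\C$ is a $\Pi_V$-algebra, with $H^*(\C_\pi)=H^*(M^V,M^V-M_\pi;\R)$.

\begin{prop}\label{MV}
$E(\C,\A)$ is an equivariant real model of $F(M,\A)$. Its spectral sequence, and the resulting filtration of $H^*(F(M,\A);\R)$, are defined over $\Q$.
\end{prop}

\begin{proof}
Let $Y_1,\dots,Y_N$ be diagonals, with union $Y$ and intersections $Y_S$. We claim that, for every diagonal $X$, the complex $\bigoplus_SI_{X\cap Y_S}e_S$ with only the differential $e_i\mapsto1$ is a resolution of $I_X/I_{X\cap Y}$.

This is clear for $N=0$. In general, the complex is the cone of the inclusion between the complexes for $Y_1,\dots,Y_{N-1}$ attached to $X\cap Y_N$ and to $X$. Write $Y'=Y_1\cup\dots\cup Y_{N-1}$. By Lemma \ref{supports}(2), the sequence
$$0\to I_{X\cap Y_N}/I_{X\cap Y_N\cap Y'}\to I_X/I_{X\cap Y'}\to I_X/I_{X\cap Y}\to0$$
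is exact, and the claim follows by induction.

Take $X=M^V$. Then the map of cdgas $E(\C,\A)\to\C/I_Y$ that kills the summands with $S\neq\emptyset$ is a quasi-isomorphism, and Lemma \ref{supports}(1) gives the first assertion. The naturality in that lemma and the de Rham theorem also identify $E(\C,\A)$, as a filtered complex computing the cohomology of the complement, with the real extension of $\bigoplus_SC^*(M^V,M^V-Y_S;\Q)e_S$.
\end{proof}

\section{Construction of the graph model}\label{graphs}

Write $A_\R=A\otimes\R$. The equivalence between $A$ and the rational forms on $M$ can be represented over $\R$ by quasi-isomorphisms of cdgas
$$\Omega^*(M)\xleftarrow{\ f\ }B\xrightarrow{\ g\ }A_\R .$$
After adding contractible generators to $B$, we may assume that $g$ is surjective. Then the diagonal class lifts to a cocycle in $B\otimes B$. We choose a lift with $\Delta_{vu}=(-1)^m\Delta_{uv}$, and denote it again by $\Delta$.

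\subsection{Graphs with short and long edges}
For a finite set $U$, let $\mathcal P(U)$ be the graded commutative $B^{\otimes U}$-algebra generated by
$$\varphi_{uv},\ \psi_{uv}\ \text{ of degree }m-1,\qquad\tau_{uv},\ \delta_{uv}\ \text{ of degree }m\qquad(u,v\in U),$$
where $u=v$ is allowed. The relations are $x_{vu}=(-1)^mx_{uv}$ for each of the four symbols $x$, and
$$\delta_{uu}=\Delta_{uu},\qquad\delta_{uv}X=\delta_{uv}\,X|_{u\to v}.$$
Here $X|_{u\to v}$ is obtained from $X$ by replacing the index $u$ with $v$. The differential is
$$d\varphi=\tau-\delta,\qquad d\psi=\tau-\Delta,\qquad d\tau=d\delta=0.$$

Let $\mathcal P'(U)$ be the graded algebra defined in the same way without $\delta$. Then
$$\mathcal P(U)=\bigoplus_{\sigma\in\Pi_U}\delta_\sigma\mathcal P'(\sigma).$$
The relations show that the right side spans. To see that there is no further collapse, let the generators act on the right side, with $\delta_{uv}$ either merging two blocks or multiplying by $\Delta_{uu}$. For odd $m$, the signs are those obtained by treating $\delta_{uv}$ as the vector $u-v$ in an exterior algebra. This action satisfies the relations.

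\begin{defn}
The cdga $D(V)$ is spanned by the formal integrals $\int_{u_1}\cdots\int_{u_k}X$ of degree $|X|-mk$, linear in $X\in\mathcal P(V\sqcup\{u_1,\dots,u_k\})$. The variables $u_i$ may be renamed, and we impose
$$\textstyle\int_u\int_v=(-1)^m\int_v\int_u,\qquad\int_u\delta_{uv}X=X|_{u\to v}\quad(u\neq v).$$
Products are formed with disjoint integration variables, and $d\int_u=(-1)^m\int_ud$.
\end{defn}

We view a monomial as a graph with \emph{external} vertices $V$ and \emph{internal} vertices $u_i$. Each vertex is decorated by an element of $B$. Every $\delta$ with an internal end can be eliminated, so
\begin{equation}\label{normal}
D(V)=\bigoplus_{\sigma\in\Pi_V}\delta_\sigma\,\mathcal G(\sigma),
\end{equation}
where $\mathcal G(\sigma)$ is spanned by the graphs with external vertex set $\sigma$ and edges of types $\varphi,\psi,\tau$, modulo signed isomorphisms. We always use this normal form when counting edges, and we do not count the factors $\delta$.

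Call $\varphi,\tau,\delta$ \emph{short} and $\psi$ \emph{long}.

\begin{defn}
Let $D_\pi\subset D(V)$ be spanned by the graphs in which any two external vertices in one block of $\pi$ are joined by a path of short edges.

Let $K\subset D(V)$ be spanned by the graphs with no $\delta$ in which no path of $\varphi$-edges joins two distinct external vertices. Put $K_\pi=K\cap D_\pi$.
\end{defn}

Both $D(V)$ and $K$ are $\Pi_V$-algebras. Indeed, the differential preserves connectivity by short edges. In $K$, every $\varphi$-edge is a loop or has an internal end, so the factor $\delta$ in its differential is eliminated. A $\varphi$-path between distinct external vertices of a product contains such a path in one of the factors.

The \emph{vacuum algebra} $\V=D(\emptyset)$ is free graded commutative on the connected graphs without external vertices. All the spaces above are free graded $\V$-modules, generated by the graphs in which every component has an external vertex.

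An \emph{evaluation} is a map of cdgas $Z:\V\to\Lambda'$ with $H^*(\Lambda')=\R$. We write a superscript $Z$ for $-\otimes_\V\Lambda'$. Thus $K^Z\subset D^Z(V)$ are $\Pi_V$-algebras.

\begin{lem}\label{basechange}
Let $q:\Lambda'\to\Lambda''$ be a quasi-isomorphism of cdgas. Then $K^Z\to K^{qZ}$ is a weak equivalence.
\end{lem}

\begin{proof}
Filter by the number of edges. The evaluation plays no role in the associated graded complexes, and there the map is $\mathrm{id}\otimes q$.
\end{proof}

\subsection{Cohomology of the ideals}

\begin{prop}\label{generation}
For every evaluation $Z$ and every $\pi$, the map $B^{\otimes\pi}\to K^Z_\pi$, $b\mapsto\tau_\pi b$, is surjective in cohomology.
\end{prop}

\begin{proof}
For an external vertex $v$ and a symbol $x\in\{\varphi,\psi,\tau,\delta,\Delta\}$, define
$$x^{(v)}(\Gamma)=\int_ux_{uv}\,\Gamma|_{v\to u},$$
where $u$ is a new internal vertex. These operators are $\V$-linear, and $\delta^{(v)}=\mathrm{id}$. Hence
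\begin{equation}\label{homotopies}
[d,\varphi^{(v)}]=(-1)^m(\tau^{(v)}-\mathrm{id}),\qquad[d,\psi^{(v)}]=(-1)^m(\tau^{(v)}-\Delta^{(v)}).
\end{equation}

\emph{Step 1: the inclusion $K^Z_\pi\to D^Z_\pi$ is injective in cohomology.} The operators $\varphi^{(v)}$ and $\tau^{(v)}$ preserve $K^Z_\pi$. So the chain map $T=\prod_{v\in V}\tau^{(v)}$ is homotopic to the identity on $K^Z_\pi$. Moreover $T$ sends all of $D^Z_\pi$ into $K^Z_\pi$, because in $T(\Gamma)$ each external vertex meets a single edge, which has type $\tau$.

\emph{Step 2: the inclusion $\delta_\pi D^Z(V)\to D^Z_\pi$ is a quasi-isomorphism.} The source is the sum of the terms of \eqref{normal} with $\sigma\geq\pi$. The quotient is therefore spanned by the graphs of $D^Z_\pi$ with $\sigma\ngeq\pi$. Each of them has a positive number $N$ of edges of type $\varphi$ or $\tau$.

Filter the quotient by the number of all edges plus the number of $\psi$-edges. The associated graded differential consists of the differentials of $B$ and $\Lambda'$ and of the derivation $\varphi\mapsto\tau$. Its commutator with the derivation $\tau\mapsto\varphi$ is multiplication by $N$. So the quotient is acyclic.

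\emph{Step 3: the classes $\delta_\pi b$ span $H^*(\delta_\pi D^Z(V))$.} Up to a shift, this complex is $D^Z(\pi)$, with one external vertex for each block. By \eqref{homotopies}, its identity map is homotopic to $\prod_{p\in\pi}\Delta^{(p)}$. This operator isolates all external vertices, and the rest of the graph is then evaluated by $Z$. So its image lies in $B^{\otimes\pi}\otimes\Lambda'$, whose cohomology is $H^*(B^{\otimes\pi})$.

Finally, for a cocycle $b$, the elements $\delta_\pi b$ and $\tau_\pi b$ are cohomologous in $D^Z_\pi$, since $d\varphi=\tau-\delta$. By Steps 2 and 3, the classes $\tau_\pi b$ span $H^*(D^Z_\pi)$. They lie in $K^Z_\pi$, so by Step 1 they span its cohomology as well.
\end{proof}

\subsection{The algebraic evaluation}
Apply $g$ to the decorations, send $\varphi,\psi$ to $0$ and $\tau,\delta$ to the diagonal class of $A$, and interpret $\int_u$ as the trace. By \eqref{frobenius}, this respects all the relations and the differential. It gives a map of cdgas $D(V)\to A_\R^{\otimes V}$ which sends $D_\pi$ into $J_\pi\otimes\R$. For $V=\emptyset$ we obtain an evaluation $Z_A:\V\to\R\subset\Lambda$.

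\begin{prop}\label{algebraic}
The induced map $K^{Z_A}\to A_\R^{\otimes V}\otimes\Lambda$ is a weak equivalence.
\end{prop}

\begin{proof}
Its composite with $B^{\otimes\pi}\to K_\pi^{Z_A}$ is $b\mapsto\Delta_\pi g(b)$, which is a quasi-isomorphism onto $J_\pi\otimes\Lambda$ by Lemma \ref{J}. Now use Proposition \ref{generation}.
\end{proof}

\subsection{The geometric evaluation}
Choose a global angular form $\eta$ on the unit tangent bundle of $M$. Thus $\eta$ has fibre integral $1$, and $d\eta$ is pulled back from $M$. By averaging, assume that the antipodal map multiplies $\eta$ by $(-1)^m$. Extend $\eta$ radially to a punctured neighbourhood of the diagonal of $M^2$, using $(x,\xi)\mapsto(\exp_x\xi,\exp_x(-\xi))$.

Let $\rho$ be a smooth function equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For small $\varepsilon$, put
$$\varphi=\pm\rho(\dist(x_u,x_v)/\varepsilon)\,\eta .$$
Off the diagonal, $d\varphi$ is the restriction of a smooth Thom form $\tau$ on $M^2\times(0,\varepsilon_0)$. We choose the sign so that $d\varphi=\tau-\delta$ as currents, where $\delta$ is the kernel of the identity operator.

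The forms $\tau$ and $f(\Delta)$ both represent the diagonal class. So there is a smooth form $\psi$ on $M^2\times(0,\varepsilon_0)$ such that
$$d\psi=\tau-f(\Delta),\qquad\psi_{vu}=(-1)^m\psi_{uv}.$$

Given a graph in $K$, replace each decoration by its image under $f$ and each edge by the form of the same name, and integrate over the internal vertices. For loops, $\tau_{uu}$ and $\psi_{uu}$ are the restrictions to the diagonal, and we set $\varphi_{uu}=\psi_{uu}$. This agrees with the rule $d\varphi_{uu}=\tau_{uu}-\Delta_{uu}$.

\begin{prop}\label{geometric}
These integrals define an evaluation $Z_M:\V\to\Lambda$ and a weak equivalence $K^{Z_M}\to\C$.
\end{prop}

\begin{proof}
Let $U_1,\dots,U_s$ be the vertex sets of the components of the spanning subgraph formed by the $\varphi$-edges. Let $C_U(M)$ be the Axelrod--Singer compactification \cite{AS} of the space of injections $U\to M$. The integrand extends smoothly to $\prod_iC_{U_i}(M)\times(0,\varepsilon_0)$.

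Each $U_i$ contains at most one external vertex. Hence the projection of this space to $M^V\times(0,\varepsilon_0)$ is a smooth bundle, whose fibres are compact manifolds with corners. So the integral is a smooth form. By Fubini's theorem the construction is multiplicative. If $v$ and $w$ are joined by $\ell$ short edges, then the integral vanishes where $\dist(x_v,x_w)>\ell\varepsilon$. Thus $K_\pi$ maps to $\C_\pi$.

To check compatibility with $d$, we apply Stokes' formula. The interior term accounts for the differential of $B$ and for $\varphi\mapsto\tau$ and $\psi\mapsto\tau-\Delta$, as well as for the loops. The boundary faces correspond to collisions of subsets $U\subset U_i$ with $|U|\geq2$. On such a face, first integrate over the configurations of $U$ in $T_xM$ modulo translation and scaling. This space has dimension $m|U|-m-1$. Only the non-loop $\varphi$-edges inside $U$ depend on the configuration. They form a graph $\gamma$, and each of them contributes a factor $\pm\eta$.

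If $\gamma$ is a single edge on two vertices, the face contracts that edge. This is the term $-\delta$ of $d\varphi$. Every other face contributes zero, by the arguments of \cite{Kon}:
\begin{enumerate}
\item Suppose that $\gamma$ has an isolated vertex, or that $|U|\geq3$ and $\gamma$ has a univalent vertex. The integrand is unchanged when we move that vertex, along the direction of its edge in the second case. So it is pulled back from a bundle with smaller fibres, and its integral vanishes.
\item Suppose that $\gamma$ has a bivalent vertex $u$ with neighbours $v,w$, possibly equal. The involution $x_u\mapsto x_v+x_w-x_u$ multiplies the orientation by $(-1)^m$, and exchanges two factors of degree $m-1$. So the integral equals its negative.
\item Otherwise $\gamma$ has at least $3|U|/2$ edges. The integral is then a form on $M$ of degree at least $(m-3)|U|/2+m+1>m$, so it is zero.
\end{enumerate}

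We have obtained a map of $\Pi_V$-algebras $K\to\C$. The case $V=\emptyset$ defines $Z_M$, and the map factors through $K^{Z_M}$. The form $\tau_\pi$ is a product of Thom forms of transverse submanifolds with intersection $M_\pi$. So $b\mapsto\tau_\pi f(b)$ induces, up to sign, the Thom isomorphism $H^*(B^{\otimes\pi})\to H^*(\C_\pi)$. Proposition \ref{generation} completes the proof.
\end{proof}

\section{Comparison of the two evaluations}\label{comparison}

A \emph{homotopy} between two maps of cdgas with target $\Lambda$ is a map to $\Lambda[t,dt]$ that specializes to them at $t=0$ and $t=1$.

\begin{thm}\label{vacuum}
The form $\psi$ can be chosen so that $Z_M$ and $Z_A$ are connected by a chain of homotopies.
\end{thm}

\subsection{Reduction to one type of edge}
Put $\theta=\varphi-\psi$, so that $d\theta=\Delta-\delta$. We may use $\theta,\psi,d\psi$ as the three types of edges in $\V$. Let $\V'\subset\V$ be the sub-cdga of graphs with $\theta$-edges only.

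The substitution $\theta\mapsto\theta$, $\psi\mapsto t\psi$, $d\psi\mapsto d(t\psi)$ is a homotopy between the identity of $\V$ and a retraction $h:\V\to\V'$. Also $Z_Ah=Z_A$. So it is enough to show that the restrictions of $Z_M$ and $Z_A$ to $\V'$ are homotopic.

The algebra $\V'$ is free on $W=\bigoplus_kW_k$, where $W_k$ is spanned by the connected graphs with $k$ edges. Apart from the differential of $B$, its differential either \emph{contracts} an edge ($\theta\mapsto-\delta$) or \emph{cuts} it ($\theta\mapsto\Delta$). The evaluation $Z_A$ is the trace on $W_0$, and is zero on $W_k$ for $k>0$.

Let $d_1:W_k\to W_{k-1}$ be the linearization of these two operations at $Z_A$. This means that whenever a cut produces a product $\Gamma'\Gamma''$, we replace it by $Z_A(\Gamma')\Gamma''+\Gamma'Z_A(\Gamma'')$. Taking cohomology for the differential of $B$, we obtain a complex $(W^H,d_1)$ of connected graphs decorated by $H=H^*(M;\R)$.

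\begin{lem}\label{exact}
For $k\geq2$, the complex $W^H_{k+1}\to W^H_k\to W^H_{k-1}$ is exact at the degree zero part of $W^H_k$.
\end{lem}

We prove this in the appendix.

\subsection{Proof of Theorem \ref{vacuum}}
The differential of $\V'$ has only a linear and a quadratic part. Hence $\mathfrak g=\mathrm{Hom}(W,\Lambda)$, with degrees raised by one, is a dg Lie algebra whose Maurer--Cartan elements are the maps of cdgas $\V'\to\Lambda$. Its bracket is dual to cutting a separating edge.

Let $F^k\subset\mathfrak g$ consist of the maps that vanish on $W_j$ for $j<k$. This filtration is complete, and
\begin{equation}\label{bracket}
[F^k,F^l]\subset F^{k+l+1}.
\end{equation}
So $\mathfrak g$ is pronilpotent, and gauge equivalent Maurer--Cartan elements define homotopic maps.

Twist the differential of $\mathfrak g$ by $Z_A$. It becomes $\partial=\partial_0+\partial_1$, where $\partial_0$ comes from $B$ and $\Lambda$, and $\partial_1$ is dual to $d_1$. The $\partial_0$-cohomology of $F^k/F^{k+1}$ is the dual of $W^H_k$. The difference $x=Z_M-Z_A$ satisfies
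$$\partial x+\tfrac12[x,x]=0.$$
We remove its components $x_k=x|_{W_k}$ one at a time.

\emph{The case $k=0$.} The two traces agree on $H^m$, so $x_0=\partial_0y_0$ for some $y_0$ supported on $W_0$. After the gauge transformation by $y_0$, we have $x\in F^1$. By \eqref{bracket}, this changes $x_1$ by an amount depending only on $x_0$ and $y_0$, and hence not on $\psi$.

\emph{The case $k=1$.} Now $\partial_0x_1=0$, so $x_1$ defines a linear form on the degree zero part of $W^H_1$. A loop on one vertex has degree zero only if its decoration has degree one, and $H^1=0$. The remaining graphs are
$$\textstyle\int_v\int_u\theta_{uv}a_ub_v,\qquad|a|+|b|=m+1,$$
and they depend only on the graded symmetric product of $a$ and $b$.

We may replace $\psi$ by $\psi+f(c)$, for any cocycle $c\in(B\otimes B)^{m-1}$ with $c_{vu}=(-1)^mc_{uv}$. This changes the value of the displayed graph by $-\int_v\int_uc_{uv}a_ub_v$. By Poincar\'e duality, every linear form on these graphs arises in this way. Choose $\psi$ so that the class of $x_1$ is zero. Then $x_1=\partial_0y_1$, and after the gauge transformation by $y_1$ we have $x\in F^2$.

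\emph{The case $k\geq2$.} Suppose that $x\in F^k$. Then $[x,x]\in F^{2k+1}$, so
$$\partial_0x_k=0,\qquad\partial_1x_k+\partial_0x_{k+1}=0.$$
By Lemma \ref{exact}, there are $y_{k-1}$ and $y_k$, supported on $W_{k-1}$ and $W_k$, such that
$$\partial_0y_{k-1}=0,\qquad x_k=\partial_1y_{k-1}+\partial_0y_k.$$
By \eqref{bracket}, the gauge transformation by $y=y_{k-1}+y_k$ changes $x$ into $x-\partial y$ modulo $F^{2k}$. The result lies in $F^{k+1}$.

The $k$-th gauge parameter lies in $F^{k-1}$, so the infinite product of these transformations converges. It takes $x$ to $0$. \qed

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{presheaf}]
A homotopy $Z:\V\to\Lambda[t,dt]$ between $Z_0$ and $Z_1$ is itself an evaluation. By Lemma \ref{basechange}, it gives weak equivalences $K^{Z_0}\leftarrow K^Z\to K^{Z_1}$. Combining Theorem \ref{vacuum} with Propositions \ref{algebraic} and \ref{geometric}, we obtain weak equivalences
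\begin{equation}\label{zigzag}
A_\R^{\otimes V}\to A_\R^{\otimes V}\otimes\Lambda\leftarrow K^{Z_A}\leftarrow\cdots\to K^{Z_M}\to\C .
\end{equation}
None of the choices defining these maps involves $V$, so they commute with all permutations of $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply $E(-,\A)$ to \eqref{zigzag} and use Proposition \ref{MV}. This shows that $E(A,\A)\otimes\R$ is an equivariant real model of $F(M,\A)$, compatibly with the spectral sequences.

Following the classes $\tau_\pi b$ through \eqref{zigzag}, we see that the induced map
$$H^*(M;\R)^{\otimes\pi}\cong H^*(J_\pi)\otimes\R\to H^*(M^V,M^V-M_\pi;\R)$$
is the Thom isomorphism, up to sign. It is defined over $\Q$. So the isomorphism of $E_1$-pages is rational, and therefore the isomorphism of $E_\infty$-pages is rational too.

Finally, $F(M,\A)$ is connected and has $b_1=0$, since the removed submanifolds have codimension at least four. Lemma \ref{descent} of the appendix now gives an equivariant equivalence over $\Q$.
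\end{proof}

\begin{proof}[Proof of Corollary \ref{invariance}]
Rationally equivalent manifolds have a common model $A$. The invariants of an equivariant rational model under a finite group form a model of the quotient.
\end{proof}

\begin{rem}
The argument proves nothing when $m=3$ or $b_1(M)>0$. In those cases undecorated trivalent graphs, or polygons decorated by $H^1$, have degree zero, and the count proving Lemma \ref{exact} fails.

Nor can the theorem extend to all manifold arrangements. The Hopf link and the trivial link of two $k$-spheres in $S^{2k+1}$ have homotopy equivalent diagrams of strata, but their complements have different cohomology rings.
\end{rem}

\section{Application to chromatic configuration spaces}\label{application}

Let $\A_G$ consist of the partitions given by the single edges of $G$. Then $F(M,\A_G)=F(M,G)$. The joins of these partitions form the bond lattice $L_G$, which is geometric.

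Let $OS=\bigoplus_{\pi\in L_G}OS_\pi$ be its Orlik--Solomon algebra over $\Q$, with generators $e_{vw}=e_{wv}$ of degree $-1$ and differential $e_{vw}\mapsto1$. We use two standard facts about geometric lattices; see \cite{Yuz1}.
\begin{enumerate}
\item The monomials $e_S$ such that $\vee S=\pi$ and $S$ contains no broken circuit form a basis of $OS_\pi$.
\item Consider the complex spanned by all $e_S$ with $\vee S=\pi$, whose differential deletes those elements that do not change the join. Its projection to $OS_\pi$ is a quasi-isomorphism.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{chromatic}]
The projection of the exterior algebra onto $OS$ gives a map of cdgas
$$E(A,\A_G)\to\bigoplus_{\pi\in L_G}J_\pi\otimes OS_\pi .$$
Filtering by $r(\pi)$ and using (2), we see that it is a quasi-isomorphism. By Theorem \ref{main}, it remains to identify its target with $R(A,G)$.

Send $g_{vw}$ to $e_{vw}\Delta_{vw}$. This respects the differential, and the relations \eqref{rel1} hold by \eqref{frobenius}. For a cycle, let $\Delta_{\hat\jmath}$ be the ordered product of the diagonal classes of all its edges except the $j$-th. By \eqref{frobenius}, $(-1)^{mj}\Delta_{\hat\jmath}$ does not depend on $j$. So the left side of \eqref{rel2} maps to a multiple of the Orlik--Solomon relation of the cycle, which is zero.

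The relations allow us to eliminate broken circuits. Hence $R(A,G)$ is the sum of the spaces $A^{\otimes\vee S}g_S$, where $S$ contains no broken circuit. By Lemma \ref{J} and (1), the direct sum of these spaces maps isomorphically onto the target.
\end{proof}

\begin{proof}[Proof of Corollary \ref{formal}]
If $M$ is formal, we may take $A=H^*(M;\Q)$.
\end{proof}

\begin{rem}
For $A=H^*(M;\Q)$, the ideal $J_\pi$ is $H^*(M^V,M^V-M_\pi;\Q)$. So $R(A,G)$ is the $E_1$-page of the spectral sequence of \cite{CLW}. Corollary \ref{formal} says that for formal $M$ this spectral sequence degenerates at $E_2$ and has no multiplicative extension problems.
\end{rem}

\section{Appendix}

\subsection{Proof of Lemma \ref{exact}}
Take the decorations from a homogeneous basis of $H$ containing $1$. Call a vertex \emph{plain} if it is bivalent and decorated by $1$, and \emph{essential} otherwise. A \emph{leaf} is a univalent vertex.

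Consider a graph with at least two edges. Cutting a separating edge contributes to $d_1$ only if one end of that edge is a leaf. In that case the contribution cancels the contraction of the same edge, because $\int_u\Delta_{uv}a_u=a_v$ in $H$. So $d_1$ is the sum of the cuts of non-separating edges and the contractions of edges not incident to a leaf.

Filter lexicographically, first by the first Betti number of the graph and then by the number of essential vertices. This filtration is finite on each $W^H_k$. Cuts and contractions of loops lower the first Betti number. Contracting an edge between two essential vertices lowers the second number. So the associated graded differential contracts only the non-loop edges that have a plain end and are not incident to a leaf. It suffices to prove exactness for this differential.

A graph without essential vertices is a polygon with $k$ edges. Its degree is $(m-1)k-mk=-k$, which is not zero.

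Every other graph is obtained from a \emph{core}, having only essential vertices, by subdividing edges. The part of the associated graded complex with a given core is the space of coinvariants, under the automorphisms of the core, of a tensor product with one factor for each edge of the core.

Such a factor has a basis consisting of the strings of lengths $\ell\geq1$. A string represents the $\ell$-th power of the odd operator with kernel $\theta$, so consecutive contractions in it have opposite signs. Suppose that $i\in\{0,1,2\}$ of its two ends are leaves. For $\ell\geq2$ there are $\ell-i$ contractible edges. Hence the differential from length $\ell$ to length $\ell-1$ is nonzero exactly when $\ell-i$ is odd. For $i=1$ the factor is acyclic. For $i=0$ and $i=2$, its cohomology is spanned by the string of length one. If $i=2$, that string is the whole graph, and has only one edge.

Thus, for $k\geq2$ and in degree zero, the cohomology is spanned by graphs with no leaves and no plain vertices. The degree of such a graph, with decorations $a_u$, is
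$$\sum_u\Big(\frac{m-1}{2}\,\mathrm{val}(u)-m+|a_u|\Big).$$
A vertex of valence at least three contributes at least $(m-3)/2>0$. A bivalent vertex contributes $|a_u|-1$, which is positive because $a_u\neq1$ and $H^1=0$. So no such graph has degree zero. \qed

\subsection{Descent to the rationals}

\begin{lem}\label{descent}
Let a finite group act on two cdgas $P,P'$ over $\Q$. Assume that their cohomologies are finite-dimensional and connected, vanish in degree one, and carry finite invariant filtrations. Suppose that an equivariant zigzag of quasi-isomorphisms between $P\otimes\R$ and $P'\otimes\R$ induces a filtered isomorphism $\alpha$ in cohomology, and that $\gr\alpha$ is defined over $\Q$. Then $P$ and $P'$ are equivariantly quasi-isomorphic over $\Q$.
\end{lem}

\begin{proof}
Let $\mathfrak M,\mathfrak M'$ be minimal Sullivan models of $P,P'$. They are simply connected and of finite type. Since we can average over the group, their construction and uniqueness hold equivariantly. So $\alpha$ is induced by an equivariant isomorphism $\mathfrak M\otimes\R\to\mathfrak M'\otimes\R$.

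Choose $N$ above the top degree of the cohomology, and let $\mathfrak M_j$ be the subalgebra generated in degrees at most $j$. Consider the equivariant isomorphisms $\mathfrak M_N\to\mathfrak M'_N$ which preserve the filtrations on $H^{\leq N}$ and induce $\gr\alpha$. They form an affine $\Q$-scheme $X$ with a real point. It is a torsor under the algebraic group $\mathbf U$ of equivariant automorphisms of $\mathfrak M_N$ which preserve the filtration and act trivially on $\gr H^{\leq N}$.

We claim that $\mathbf U$ is unipotent. Let $s\in\mathbf U(\overline{\Q})$ be semisimple. Then $s$ acts trivially on $H^{\leq N}$. Suppose that it fixes $\mathfrak M_{j-1}$, where $j\leq N$. In degree $j$, it then acts trivially on the coboundaries and on the cohomology. It also acts trivially on the quotient by the cocycles, which $d$ embeds in $\mathfrak M_{j-1}$. Being semisimple, $s$ fixes $\mathfrak M_j$. By induction $s=1$.

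A torsor under a unipotent group in characteristic zero has a rational point. A rational point of $X$ gives an equivariant map $\mathfrak M_N\to\mathfrak M'$ which is an isomorphism on $H^{\leq N}$. It extends equivariantly to $\mathfrak M$, because $H^{>N}(\mathfrak M')=0$. The extension is a quasi-isomorphism.
\end{proof}

\end{document}
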